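\documentclass[oneside,a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}

\title{Overdetermined problems, slabs, and catenoids:\\ asymmetry and symmetry results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent
{\it Key words and phrases.} Serrin's problem, unbounded domains, higher dimensional catenoid, symmetry breaking, continuous Steiner symmetrization.

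\noindent
{\it 2020 Mathematics Subject Classification.} 35N25, 35B06, 35J61, 53A10.}

\begin{abstract}
Ros and Sicbaldi proved that, if Serrin's overdetermined problem for $\Delta u+f(u)=0$ has a positive solution in a domain at bounded distance from a line, then the domain is rotationally symmetric about a parallel line. We decide whether the line can be replaced by an affine subspace of dimension $d\ge2$.

For every $d\ge3$ and in every codimension the answer is negative, already for the torsion equation and for the eigenvalue equation. In particular, for every $n\ge4$ there are Serrin domains in a slab of $\R^n$ that have no hyperplane of symmetry parallel to the slab. They are thin neighbourhoods of a large catenoid, whose thickness oscillates with opposite phases on the two ends. For $d=2$ we show that the answer is positive for all solutions with bounded gradient.
\end{abstract}

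\section{Introduction}

\subsection{Overdetermined problems in unbounded domains}

Let $\Om\subset\R^n$ be a connected open set of class $C^2$ with outward unit normal $\nu$, let $f$ be locally Lipschitz, and let $c\ge0$ be a constant. We consider solutions $u\in C^2(\overline\Om)$ of
\begin{equation}\label{serrin}
\begin{cases}
\Delta u+f(u)=0,\quad u>0&\text{in }\Om,\\
u=0,\quad \pa_\nu u=-c&\text{on }\pa\Om .
\end{cases}
\end{equation}
By Serrin's theorem \cite{Se}, a bounded domain carrying a solution is a ball; see also \cite{We} for $f\equiv1$. The study of unbounded domains was stimulated by a rigidity conjecture of Berestycki, Caffarelli and Nirenberg \cite{BCN1}. Sicbaldi \cite{Si} disproved it by means of periodic perturbations of a cylinder. Further perturbations of cylinders and slabs were found in \cite{SS} for $f(t)=\lambda t$, in \cite{FMW} for $f\equiv1$, and in \cite{RSW} for general nonlinearities. All these domains have the form
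\begin{equation}\label{form}
\{(x,y)\in\R^d\times\R^k:\ |y|<\phi(x)\},\qquad n=d+k,
\end{equation}
with $\phi$ bounded.

For $d=1$ this is no accident. Ros and Sicbaldi \cite{RS} proved that a domain carrying a solution of \eqref{serrin} and contained in a planar strip, or in a solid cylinder about a line of $\R^n$, has the form \eqref{form} up to a rigid motion. Their result is the counterpart of a theorem of Korevaar, Kusner and Solomon \cite{KKS} on constant mean curvature surfaces. In the plane they only need $\Om$ to lie in a half-plane and not to be an epigraph. For recent classification results for the planar torsion problem we refer to \cite{CFM,HM}.

This leads to the following question.
\begin{quote}
{\it Suppose that \eqref{serrin} has a solution and that $\Om$ lies at bounded distance from $\R^d\times\{0\}\subset\R^d\times\R^k$. Must $\Om$ be rotationally symmetric about some $\R^d\times\{y_0\}$? In particular, must a domain contained in a slab be symmetric with respect to a hyperplane parallel to the slab?}
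\end{quote}
The cases $d=0$ and $d=1$ are the theorems of \cite{Se} and \cite{RS}. For $d\ge2$ the method of moving planes may break down at infinity and, to our knowledge, the question has remained open. Results under additional hypotheses for the related problem of entire solutions decaying in some of the variables can be found in \cite{FMR}.

\subsection{Asymmetric domains}

Our main result gives a negative answer for all $d\ge3$ and all $k\ge1$. We use the following assumption on $f$.
\begin{itemize}
\item[(H)] $f\in C^\infty(\R)$, and \eqref{serrin} has a radial solution $U$, with $c>0$, in a ball $B=\{\xi\in\R^k:|\xi|<a\}$. If $k\ge2$, then also $tf'(t)\le f(t)$ for $0\le t\le\max U$.
\end{itemize}
Both $f\equiv1$ and $f(t)=\lambda t$, $\lambda>0$, satisfy (H) for every $k$. When $k=1$, we only ask that $f$ be smooth and that some slab carry a one-dimensional solution with nonzero Neumann datum.

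\begin{theorem}\label{thm:main}
Let $d\ge3$, $k\ge1$, and assume {\rm(H)}. Then there is a smooth connected open set $\Om\subset\R^d\times\R^k$ such that:
\begin{itemize}
\item[(i)] problem \eqref{serrin} has a solution $u$ in $\Om$, with $u$ and $\na u$ bounded;
\item[(ii)] $\Om$ lies at bounded distance from $\R^d\times\{0\}$;
\item[(iii)] $\Om$ is not symmetric with respect to any hyperplane $\{y_1=\mathrm{const}\}$.
\end{itemize}
In particular, for every $n\ge4$, the problem $\Delta u=-1$ in $\Om$, $u=0$ and $\pa_\nu u=\mathrm{const}$ on $\pa\Om$, has a bounded positive solution in a domain of $\R^n$ that lies in a slab and has no hyperplane of symmetry parallel to the slab.
\end{theorem}

The starting point is that the catenoid of $\R^4$, unlike that of $\R^3$, lies in a slab. We take $\Om$ close to the $a$-neighbourhood of a very large catenoid. The use of Fermi coordinates and of the Jacobi operator follows del Pino, Pacard and Wei \cite{DPW}, who built, for nonlinearities of Allen--Cahn type, domains whose \emph{boundary} is close to a dilated minimal or constant mean curvature surface. Higher dimensional catenoids were used for the Allen--Cahn equation in \cite{ADW}.

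Our cross section is unstable, so the thickness of the neighbourhood is governed by a Helmholtz equation. This is the oscillation behind the bifurcations in \cite{FMW}, and on compact submanifolds it causes the resonances studied in \cite{MM,MP}. Here it is what breaks the symmetry: we let the thickness carry a wave that is, to leading order, odd under the exchange of the two ends. The wave decays only like $|x|^{-1}$, so its square is exactly critical, both for the amplitude of the wave and for the height of the ends. The first difficulty is removed by an integration by parts, as in the method of normal forms \cite{Sh}, and the second by parity.

\subsection{Symmetry near two-dimensional planes}

The restriction $d\ge3$ in Theorem \ref{thm:main} is sharp.

\begin{theorem}\label{thm:sym}
Let $k\ge1$, let $f$ be locally Lipschitz, and let $\Om\subset\R^2\times\R^k$ be a connected open set of class $C^2$ at bounded distance from $\R^2\times\{0\}$. Let $u$ be a solution of \eqref{serrin} with bounded gradient, extended by zero outside $\Om$. Then there is $y_0\in\R^k$ such that $u(x,y)$ depends only on $x$ and $|y-y_0|$, and is nonincreasing in $|y-y_0|$.
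\end{theorem}

Thus, for solutions with bounded gradient, the question above has a positive answer if and only if $d\le2$. The proof of Theorem \ref{thm:sym} is based on Brock's continuous Steiner symmetrization \cite{Br1,Br2}, which was applied to overdetermined problems in bounded domains by Brock and Henrot \cite{BH}. We localize it in $x$ and show that the error is controlled by the square root of the energy dissipated by the symmetrization. We then conclude with a logarithmic cutoff, as in \cite{BCN2}.

\subsection{Organization of the paper}

Section \ref{sec:prel} contains the facts we need about the cross section, the catenoid, and continuous Steiner symmetrization. Theorem \ref{thm:main} is proved in Section \ref{sec:asym} and Theorem \ref{thm:sym} in Section \ref{sec:sym}; these two sections are independent of each other. Two linear estimates used in Section \ref{sec:asym} are proved in the Appendix.

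\section{Notation and preliminaries}\label{sec:prel}

In Sections \ref{sec:cross}, \ref{sec:cat}, \ref{sec:asym} and in the Appendix we assume (H), and $\ve\in(0,1)$ is a small parameter. There, the constants $C$ and those implicit in $O(\cdot)$ do not depend on $\ve$, unless we say otherwise.

\subsection{The linearized problem on the cross section}\label{sec:cross}

We write $U_j=\pa U/\pa\xi_j$, and we denote radial derivatives of $U$ by primes. By \cite{GNN} and $c>0$, we have $U'<0$ on $(0,a]$. Set
\[
L=-\Delta_\xi-f'(U),\qquad \beta=U''(a)/U'(a).
\]

\begin{lemma}\label{lem:spec}
The problem $L\phi=\mu\phi$ in $B$, $\pa_\nu\phi=\beta\phi$ on $\pa B$, has exactly one negative eigenvalue $-\omega^2$, $\omega>0$. It is simple, and its eigenfunction $\varphi$ is radial and positive on $\overline B$. The eigenspace of $\mu=0$ is spanned by $U_1,\dots,U_k$.
\end{lemma}

\begin{proof}
The first eigenvalue is simple. Its eigenfunction $\varphi$ is therefore radial, and it is positive on $\overline B$ by Hopf's lemma. The $U_j$ are sign-changing eigenfunctions with $\mu=0$, so the first eigenvalue is negative. If $k=1$, then $U_1$ has exactly one zero, and $0$ is the second eigenvalue by Sturm's theory.

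If $k\ge2$, we decompose into spherical harmonics. In degree one, $U'$ has constant sign, so $0$ is the lowest eigenvalue of the corresponding radial problem, and it is simple. In higher degrees all eigenvalues are then positive. Finally, let $\phi$ be a radial eigenfunction orthogonal to $\varphi$. It changes sign, so we may assume that $\phi>0$ in a smaller concentric ball $B'$ and $\phi=0$ on $\pa B'$. Since $LU=f(U)-Uf'(U)\ge0$,
\[
\mu\int_{B'}\phi\,U=\int_{B'}\phi\,LU-\int_{\pa B'}U\,\pa_\nu\phi>0 .\qedhere
\]
\end{proof}

We normalize $\int_B\varphi^2=1$. \emph{From now on, all unknowns and data depending on $\xi$ are even in each of $\xi_2,\dots,\xi_k$.} They are thus orthogonal to $U_2,\dots,U_k$, and all the operators below preserve this symmetry. The words ``even'' and ``odd'' will refer to the variable $\xi_1$.

\subsection{The catenoid and Fermi coordinates}\label{sec:cat}

Let $\varrho$ solve $\varrho''=2\varrho^{-5}$, $\varrho(0)=1$, $\varrho'(0)=0$. Then $\varrho(-s)=\varrho(s)$, $(\varrho')^2+\varrho^{-4}=1$, and $\varrho(s)$ is comparable to $1+|s|$. We set
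\[
\rho(s)=\varrho(\ve s),\qquad r=\frac\rho\ve,\qquad h(s)=\int_0^s\rho^{-2},\qquad \kappa=\ve\rho^{-3},\qquad b=\frac{\rho'}\rho .
\]
The curve $(r,h)$ is parametrized by arclength and generates the catenoid of $\R^4$ with waist radius $1/\ve$. Notice that $h$ is bounded, and that
\begin{equation}\label{ode}
r''=2\kappa h',\qquad h''=-2\kappa r',\qquad h'=\kappa r,\qquad \kappa'=-3b\kappa,\qquad\rho''=2\kappa^2\rho .
\end{equation}
For $s\in\R$, $\theta\in\mathbb S^2$ and $t\in\R^k$, let
\[
\Phi(s,\theta,t)=\big((r-t_1h')\,\theta,\ h+t_1r',\ t_2,\dots,t_k\big)\in\R^3\times\R^k .
\]
The curve $\ve(r,h)$ does not depend on $\ve$, is embedded, has bounded curvature, and stays away from the axis. Its ends are asymptotic to two distinct parallel lines. Hence it has a tubular neighbourhood of uniform width, and $\Phi$ is a proper embedding of $\{|t|\le a+1\}$ when $\ve$ is small.

By \eqref{ode}, the Euclidean metric becomes $(1+2\kappa t_1)^2ds^2+r^2(1-\kappa t_1)^2d\theta^2+dt^2$. So, for $u=u(s,t)$,
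\begin{equation}\label{lap}
\begin{aligned}
\Delta u={}&\Delta_tu-\frac{6\kappa^2t_1\,u_{t_1}}{(1+2\kappa t_1)(1-\kappa t_1)}\\
&+\frac1{(1+2\kappa t_1)^2}\left[u_{ss}+2b\left(1+\frac{3\kappa t_1}{1-\kappa t_1}+\frac{3\kappa t_1}{1+2\kappa t_1}\right)u_s\right],\\
|\na u|^2={}&|\na_tu|^2+\frac{u_s^2}{(1+2\kappa t_1)^2}.
\end{aligned}
\end{equation}
On functions of $s$, the Jacobi operator of the catenoid is
\[
J\eta=\eta''+2b\eta'+6\kappa^2\eta .
\]

For a function $g$ on $\R$, on $\R\times\overline B$, or on $\R\times\pa B$, we define
\[
\|g\|_{j,\mu}=\sup_{\sigma\in\R}\rho(\sigma)^\mu\,\|g\|_{C^{j,1/2}(\{|s-\sigma|\le1\})} .
\]
We will repeatedly use the elementary bounds
\begin{equation}\label{weights}
\|\rho\|_{2,-1}+\|\rho^{-1}\|_{2,1}\le C,\qquad\|b\|_{1,1}+\|\kappa\|_{1,3}\le C\ve,\qquad\int_\R\rho^{-3/2}\le\frac C\ve .
\end{equation}
For a function $\eta=\eta(s)$ we put
\[
\|\eta\|_*=\sup|\eta|+\ve^{-1}\sup\rho^{3/2}|\eta'|+\ve^{-2}\|\eta''\|_{0,5/2}.
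\]
Finally, let $\bg=(g,g_\pa)$ be a pair of functions defined on $\R\times\overline B$ and on $\R\times\pa B$, respectively. We set $\|\bg\|_\mu=\|g\|_{0,\mu}+\|g_\pa\|_{1,\mu}$, and we define two functions of $s$ by
\[
\pi_0\bg=\int_Bg\,\varphi-\int_{\pa B}g_\pa\,\varphi,\qquad
\pi_1\bg=\Big(\int_BU_1^2\Big)^{-1}\Big(\int_Bg\,U_1-\int_{\pa B}g_\pa\,U_1\Big).
\]
Thus $\pi_0$ vanishes on odd pairs and $\pi_1$ vanishes on even pairs.

\subsection{Continuous Steiner symmetrization}\label{sec:csts}

Fix $\Lambda>0$. Continuous Steiner symmetrization associates with each open set $E\subset(-\Lambda,\Lambda)$ a family of open sets $E^\tau\subset(-\Lambda,\Lambda)$, $\tau\ge0$, in a way that preserves inclusions. If $\phi\ge0$ is Lipschitz and vanishes outside $(-\Lambda,\Lambda)$, then $\phi^\tau$ is defined by $\{\phi^\tau>l\}=\{\phi>l\}^\tau$ for $l\ge0$. We need the following properties, for which we refer to \cite{Br1,Br2}.
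\begin{itemize}
\item[(S1)] Let $E$ be a finite union of intervals with disjoint closures. Until two of them meet, each interval keeps its length, and its midpoint moves from $m$ to $e^{-\tau}m$.
\item[(S2)] $|E^\tau|=|E|$, and every point of $E^\tau\triangle E$ lies within distance $\Lambda\tau$ of $\pa E$.
\item[(S3)] $\|\phi_1^\tau-\phi_2^\tau\|_{L^q}\le\|\phi_1-\phi_2\|_{L^q}$ and $\|(\phi^\tau)'\|_{L^q}\le\|\phi'\|_{L^q}$ for $q=2$ and $q=\infty$.
\end{itemize}
Applying (S2) to the superlevel sets of $\phi$ gives
\begin{equation}\label{speed}
|\phi^\tau(z)-\phi(z)|\le\max_{|z'-z|\le\Lambda\tau}|\phi(z')-\phi(z)| .
\end{equation}

\section{Asymmetric domains around a catenoid}\label{sec:asym}

\subsection{A fundamental expansion}

Let $\chi$ be a smooth radial function on $\overline B$, equal to $0$ near the origin and to $1$ near $\pa B$. Set $V=-\chi\na U/|\na U|^2$, so that $V=\nu/c$ on $\pa B$. Given functions $\eta(s)$ and $w(s,\xi)$ that are small in $C^2$, we define a domain and a function $u$ on it by
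\begin{equation}\label{ansatz}
t=\xi+\eta(s)e_1+w(s,\xi)V(\xi),\qquad u(s,t)=U(\xi)+(1-\chi(\xi))\,w(s,\xi),\qquad\xi\in\overline B .
\end{equation}
For each $s$, the map $\xi\mapsto t$ is $C^1$-close to a translation, and hence it is an embedding. The function $u$ is positive for $\xi\in B$ and vanishes for $\xi\in\pa B$. It remains to solve
\[
\cF:=\Delta u+f(u)=0\quad\text{in }\R\times B,\qquad\cG:=\frac{c^2-|\na u|^2}{2c}=0\quad\text{on }\R\times\pa B,
\]
where both expressions are computed by \eqref{lap} at the point $(s,t(s,\xi))$.

Let $\bw$ be the vector formed by $w$ and its first and second derivatives. By the chain rule, $\cF$ and $\cG$ are smooth functions of
\begin{equation}\label{vars}
(\xi,\ \bw,\ \eta,\ \eta',\ \eta'',\ \kappa,\ b),
\end{equation}
independent of $\ve$, as long as the last six entries are small. In the next statement, $\bw^j$ stands for any product of $j$ components of $\bw$.

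\begin{prop}\label{prop:exp}
We have
\begin{align*}
\cF&=w_{ss}+2bw_s-Lw-(J\eta)U_1-6\kappa^2\xi_1U_1-4\kappa\xi_1w_{ss}+Q(\bw)+\cR,\\
\cG&=\pa_\nu w-\beta w+Q_\pa(\bw)+\cR_\pa .
\end{align*}
Here $Q$ and $Q_\pa$ are quadratic forms whose coefficients are smooth functions of $\xi$ alone, and $Q(\bw)$, $Q_\pa(\bw)$ are even whenever $w$ is even. The remainders $\cR$ and $\cR_\pa$ are finite sums of smooth functions of \eqref{vars}, each multiplied by one of the monomials
\begin{equation}\label{mono}
\bw^3,\quad b\bw^2,\quad\kappa\bw^2,\quad\kappa\eta\bw,\quad\kappa^2\bw,\quad b\kappa\bw,\quad\eta'\bw,\quad\eta''\bw,\quad(\eta')^2,\quad\kappa\eta'',\quad b\kappa\eta',\quad\kappa^3 .
\end{equation}
No second derivative of $w$ or $\eta$ occurs in $Q_\pa$ or $\cR_\pa$.
\end{prop}

\begin{proof}
We apply Taylor's formula in $\bw$, with a remainder of type $\bw^3$, and we examine the terms of order zero, one and two.

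If $w=0$, then $u=U(t-\eta e_1)$, so that $u_s=-\eta'U_1$ and $u_{ss}=-\eta''U_1+(\eta')^2\pa_1U_1$. By \eqref{lap}, $\cF$ equals
\[
-(\eta''+2b\eta')U_1-6\kappa^2(\xi_1+\eta)U_1
\]
up to multiples of the last four monomials in \eqref{mono}. Moreover, $\cG$ is a multiple of $(\eta')^2$.

Up to multiples of $\eta'\bw$ and $\eta''\bw$, the terms of order one can be computed with $\eta$ constant. Replace $w$ by $\lambda w$ in \eqref{ansatz}. Since $V\cdot\na U=-\chi$, the derivative of $u$ at $\lambda=0$, for fixed $(s,t)$, is $w(s,t-\eta e_1)$. Taking into account the motion of the point of evaluation, the derivative of $\cF$ is
\[
\big(\Delta+f'(U)\big)w+w\,V\cdot\na_\xi\big(\cF|_{w=0}\big).
\]
The second summand is a multiple of $\kappa^2\bw$. By \eqref{lap} with $t_1=\xi_1+\eta$, the first one equals $w_{ss}+2bw_s-Lw-4\kappa\xi_1w_{ss}$ up to multiples of $\kappa\eta\bw$, $\kappa^2\bw$ and $b\kappa\bw$. In the same way, since $\na U=-c\nu$ on $\pa B$, the derivative of $\cG$ is
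\[
-\frac1c\,\na U\cdot\big(\na_\xi w+w\,D^2U\,V\big)=\pa_\nu w-\beta w .
\]

Finally, we define $Q$ and $Q_\pa$ as the terms of order two at $\kappa=b=\eta'=\eta''=0$. The error is again made of multiples of monomials in \eqref{mono}. For these values $\cF$ and $\cG$ do not depend on $\eta$, and they commute with the reflection $\xi_1\mapsto-\xi_1$. This gives the claim on parity. The last assertion holds because $\cG$ involves only first derivatives.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

It is enough to treat $d=3$, since the general case follows by taking the product with $\R^{d-3}$.

\medskip
\noindent{\bf Step 1 (A fixed point problem).}
We look for $w$ in the form
\[
w=w_0+v,\qquad w_0=\rho(s)^{-1}A(s)\,\varphi(\xi).
\]
By \eqref{ode}, we have $(\pa_s^2+2b\pa_s-L)w_0=\rho^{-1}(A''+\omega^2A)\varphi-2\kappa^2w_0$. By Proposition \ref{prop:exp}, the equations $\cF=0$ and $\cG=0$ become
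\begin{equation}\label{system}
\begin{cases}
\rho^{-1}(A''+\omega^2A)\,\varphi-(J\eta)\,U_1+v_{ss}-Lv=g&\text{in }\R\times B,\\
\pa_\nu v-\beta v=g_\pa&\text{on }\R\times\pa B,
\end{cases}
\end{equation}
where
\begin{equation}\label{g}
\begin{aligned}
g&=6\kappa^2\xi_1U_1+4\kappa\xi_1w_{ss}-Q(\bw)-\cR+2\kappa^2w_0-2bv_s,\\
g_\pa&=-Q_\pa(\bw)-\cR_\pa .
\end{aligned}
\end{equation}
Let $\cK$ be the set of triples $(A,\eta,v)$ such that
\begin{equation}\label{K}
\begin{gathered}
\|A-\ve^{3/2}\sin\omega s\|_{2,0}\le\tfrac12\ve^{3/2},\qquad|A''+\omega^2A|\le\ve^{3/2}\rho^{-1},\\
\|\eta\|_*\le\ve^{1/3},\qquad\|v\|_{2,2}\le\ve^{7/4}.
\end{gathered}
\end{equation}
This set is nonempty and convex, and it is compact in the topology of $C^2_{\rm loc}$.

Given $(A,\eta,v)\in\cK$, we form $\bg=(g,g_\pa)$ by \eqref{g}. We define $\hat A$ and $\hat\eta$ by
\begin{align*}
\hat A''+\omega^2\hat A&=\rho\,\pi_0\bg,&\hat A(0)&=0,\quad\hat A'(0)=\omega\ve^{3/2},\\
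J\hat\eta&=-\pi_1\bg,&\hat\eta(0)&=0,\quad\hat\eta'(0)=0,
\end{align*}
and we let $\hat v$ be the function associated with $\bg$ by Lemma \ref{lem:v} in the Appendix. A fixed point of the map $T:(A,\eta,v)\mapsto(\hat A,\hat\eta,\hat v)$ solves \eqref{system}. In the next two steps we show that $T(\cK)\subset\cK$ for small $\ve$.

\medskip
\noindent{\bf Step 2 (Estimates for $\hat v$ and $\hat\eta$).}
We split $\bg=\bg_1+\bg_2+\bg_3+\bg_4$, where
\[
\bg_1=(6\kappa^2\xi_1U_1,\,0),\qquad\bg_2=(4\kappa\xi_1\pa_s^2w_0,\,0),\qquad\bg_3=-\big(Q(\bw_0),\,Q_\pa(\bw_0)\big).
\]
The pairs $\bg_1$ and $\bg_3$ are even, and $\bg_2$ is odd. We claim that
\begin{equation}\label{gi}
\|\bg_1\|_2\le C\ve^2,\qquad\|\bg_2\|_{5/2}\le C\ve^{5/2},\qquad\|\bg_3\|_2\le C\ve^3,\qquad\|\bg_4\|_{5/2}\le C\ve^{8/3}.
\end{equation}
Indeed, \eqref{weights} and \eqref{K} give
\[
\|w_0\|_{2,1}+\|w\|_{2,1}\le C\ve^{3/2},\quad\|\eta\|_{2,0}\le C\ve^{1/3},\quad\|\eta'\|_{1,3/2}\le C\ve^{4/3},\quad\|\eta''\|_{0,5/2}\le\ve^{7/3},
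\]
and the first three bounds in \eqref{gi} follow. The smooth factors in $\cR$ and $\cR_\pa$ are bounded in $\|\cdot\|_{0,0}$ and $\|\cdot\|_{1,0}$, respectively. Hence, on unit intervals and in the relevant H\"older norms, the terms of $\bg_4$ are bounded by constant multiples of the following quantities:
\[
\begin{array}{c|c@{\qquad\qquad}c|c}
\bw^3,\ b\bw^2,\ \kappa\bw^2&\ve^4\rho^{-3}&(\eta')^2&\ve^{8/3}\rho^{-3}\\[2pt]
\kappa\eta\bw,\ \eta'\bw,\ \eta''\bw&\ve^{17/6}\rho^{-5/2}&\kappa\eta'',\ b\kappa\eta',\ \kappa^3&\ve^3\rho^{-3}\\[2pt]
\kappa^2\bw,\ b\kappa\bw,\ \kappa^2w_0&\ve^{7/2}\rho^{-3}&\kappa v_{ss},\ bv_s&\ve^{11/4}\rho^{-3}
\end{array}
\]
The remaining terms $Q(\bw)-Q(\bw_0)$ and $Q_\pa(\bw)-Q_\pa(\bw_0)$ are of size $\ve^{13/4}\rho^{-3}$. This proves \eqref{gi}.

In particular $\|\bg\|_2\le C\ve^2$, so Lemma \ref{lem:v} gives
\[
\|\hat v\|_{2,2}\le C\ve^2\le\ve^{7/4}.
\]
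By parity, $\pi_1\bg=\pi_1(\bg_2+\bg_4)$. Thus $\|\pi_1\bg\|_{0,5/2}\le C\ve^{5/2}$, and Lemma \ref{lem:J} gives
\[
\|\hat\eta\|_*\le C\ve^{1/2}\le\ve^{1/3}.
\]

\medskip
\noindent{\bf Step 3 (Estimates for $\hat A$).}
We have $\|\rho\,\pi_0\bg\|_{0,1}\le C\ve^2$, so $\hat A$ satisfies the second condition in \eqref{K}. For the first one, we show that
\begin{equation}\label{osc}
\left|\int_0^se^{i\omega\sigma}\rho\,\pi_0\bg\,d\sigma\right|\le C\ve^{5/3}\qquad\text{for all }s\in\R .
\end{equation}
The function $\rho\,\pi_0\bg_1$ is a fixed multiple of $\ve^2\rho^{-5}$, which is monotone on each half-line. After an integration by parts, it contributes $O(\ve^2)$. By parity, $\pi_0\bg_2=0$. By \eqref{gi} and \eqref{weights}, the contribution of $\bg_4$ is at most $C\ve^{8/3}\int\rho^{-3/2}\le C\ve^{5/3}$.

It remains to consider $\bg_3$, for which the integral need not converge absolutely. The function $\pi_0\bg_3$ is a quadratic form, with constant coefficients, in $A/\rho$, $(A/\rho)'$ and $(A/\rho)''$. By \eqref{K},
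\[
\rho\,(A/\rho)'=A'+O(\ve^{3/2}\rho^{-1}),\qquad\rho\,(A/\rho)''=-\omega^2A+O(\ve^{3/2}\rho^{-1}).
\]
Hence
\[
\rho\,\pi_0\bg_3=\rho^{-1}q(A,A')+O(\ve^3\rho^{-2})
\]
for a fixed quadratic form $q$, and the last term contributes $O(\ve^2)$ to \eqref{osc}. Now set $Z=e^{-i\omega s}(A'+i\omega A)$. By \eqref{K},
\[
|Z|\le C\ve^{3/2},\qquad|Z'|=|A''+\omega^2A|\le\ve^{3/2}\rho^{-1}.
\]
The function $e^{i\omega s}q(A,A')$ is a fixed linear combination of
\[
e^{3i\omega s}Z^2,\qquad e^{i\omega s}|Z|^2,\qquad e^{-i\omega s}\overline Z^{\,2}.
\]
None of the three frequencies vanishes. The amplitudes $\rho^{-1}Z^2$, $\rho^{-1}|Z|^2$ and $\rho^{-1}\overline Z^{\,2}$ are $O(\ve^3)$, and their derivatives are $O(\ve^3\rho^{-2})$. An integration by parts therefore bounds their contribution by $C\ve^3+C\ve^3\int\rho^{-2}\le C\ve^2$. This proves \eqref{osc}.

The difference $A_1=\hat A-\ve^{3/2}\sin\omega s$ is given by
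\[
A_1(s)=\frac1\omega\int_0^s\sin\big(\omega(s-\sigma)\big)\,\rho\,\pi_0\bg\,d\sigma .
\]
By \eqref{osc}, $|A_1|+|A_1'|\le C\ve^{5/3}$. Since $A_1''=\rho\,\pi_0\bg-\omega^2A_1$, we obtain $\|A_1\|_{2,0}\le C\ve^{5/3}\le\frac12\ve^{3/2}$. Thus $T(\cK)\subset\cK$.

\medskip
\noindent{\bf Step 4 (The domain).}
The map $T$ is continuous for the topology of $C^2_{\rm loc}$. Indeed, if a sequence converges in $\cK$, then the corresponding data $\bg$ converge locally uniformly. Any limit point of the images lies in $\cK$ and solves the three linear problems with the limit data. By uniqueness, it is the image of the limit. The Schauder--Tychonoff theorem now provides a fixed point $(A,\eta,v)\in\cK$.

From now on $\ve$ is fixed. With $t(s,\xi)$ as in \eqref{ansatz}, let
\[
\Om=\big\{\Phi(s,\theta,t(s,\xi)):\ s\in\R,\ \theta\in\mathbb S^2,\ \xi\in B\big\}.
\]
This parametrization extends to a proper $C^{2,1/2}$ embedding of $\R\times\mathbb S^2\times\overline B$. So $\Om$ is a connected open set of class $C^{2,1/2}$, and the function $u$ in \eqref{ansatz} solves \eqref{serrin}. Both $u$ and $\na u$ are bounded. Since $c>0$, the boundary is smooth by \cite{KN}. This proves (i), and (ii) holds because $h$ is bounded.

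\medskip
\noindent{\bf Step 5 (Asymmetry).}
In this step the constants may depend on $\ve$. Fix $\theta\in\mathbb S^2$, and consider the half-plane $\{x\in\R_+\theta,\ y_2=\dots=y_k=0\}$, with coordinates $(|x|,y_1)$. Since $V$ is radial, $\Om$ meets it in the region between the two curves
\[
s\mapsto\big(r-Y_\pm h',\ h+Y_\pm r'\big),\qquad Y_\pm(s)=\eta(s)\pm\Big(a+\frac{w(s,\pm ae_1)}c\Big).
\]
As $|s|\to\infty$, we have $h'=O(s^{-2})$, $h''=O(|s|^{-3})$ and $|r'|=1+O(s^{-4})$, while $Y_\pm$ and $Y_\pm'$ stay bounded. So, along each end, both curves are graphs of bounded slope over the $|x|$-axis.

It follows that, for large $s>0$, the line $\{x=r(s)\theta,\ y_2=\dots=y_k=0\}$ meets $\Om$ in exactly two segments, one on each end; recall that $r(-s)=r(s)$. Since $v=O(s^{-2})$, their lengths are
\[
\ell_\pm(s)=(Y_+-Y_-)(\pm s)+O(s^{-2})=2a+\frac{2\varphi(ae_1)}{c\,\rho(s)}\,A(\pm s)+O(s^{-2}).
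\]
If $\Om$ were symmetric with respect to a hyperplane $\{y_1=\mathrm{const}\}$, the reflection would exchange the two segments. Then $\ell_+=\ell_-$, and hence $A(s)-A(-s)\to0$ as $s\to\infty$. But \eqref{K} gives $A(s)-A(-s)\ge\ve^{3/2}$ whenever $\sin\omega s=1$. This contradiction proves (iii). \qed

\section{Symmetry near two-dimensional planes}\label{sec:sym}

Let $\Om$ and $u$ be as in Theorem \ref{thm:sym}, and choose $\Lambda$ so that $|y|<\Lambda$ on $\overline\Om$. The zero extension of $u$ is Lipschitz on $\R^n$. We write points as $(p,z)$, where $z=y_1$ and $p\in\R^{n-1}$ collects the other coordinates.

\subsection{A key integral inequality}

Let $\cO$ be the set of pairs $(p,l)\in\R^{n-1}\times(0,\infty)$ such that $l$ is a regular value of $u(p,\cdot)$. It is open and, by Sard's theorem in one variable, it has full measure. For $(p,l)\in\cO$, the set $\{u(p,\cdot)>l\}$ is a finite union of intervals $(z_-,z_+)$ with disjoint closures. Their endpoints are locally $C^1$ functions of $(p,l)$. For each interval we put
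\[
m=\frac{z_++z_-}2,\qquad\alpha_\pm=\mp\pa_lz_\pm,\qquad\gamma_\pm=\pm\na_pz_\pm,\qquad G_\pm=\big(\na_pu,\,|u_z|\big)(p,z_\pm).
\]
Differentiating $u(p,z_\pm)=l$, we find
\begin{equation}\label{G}
\alpha_\pm=\frac1{|u_z(p,z_\pm)|},\qquad\alpha_\pm G_\pm=(\gamma_\pm,1).
\end{equation}
Below, $\sum$ denotes the sum over the intervals.

\begin{prop}\label{prop:key}
For every $\psi=\psi(x)\in C_c^\infty(\R^2)$,
\[
\cD:=\int_\cO\psi^2\sum(\alpha_++\alpha_-)\,|G_+-G_-|^2\,dp\,dl\ \le\ 64\Lambda^2\int_\Om|\na\psi|^2u_z^2 .
\]
\end{prop}

\begin{proof}
Let $u^\tau$ be obtained by symmetrizing each function $u(p,\cdot)$. By (S3), it is Lipschitz on $\R^n$. We estimate
\[
I(\tau)=\int_{\R^n}\psi^2\big(|\na u|^2-|\na u^\tau|^2\big)
\]
from below and from above as $\tau\to0^+$.

\medskip
\noindent{\bf Step 1 (Lower bound).}
Symmetrization commutes with the truncations $\min\{(u-l_1)^+,l_2-l_1\}$, $0\le l_1<l_2$. We apply the first inequality in (S3) to their difference quotients in $p$, and the second one to their $z$-derivatives. This gives
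\[
\int\zeta(p,u^\tau)\,|\na u^\tau|^2\le\int\zeta(p,u)\,|\na u|^2
\]
when $\zeta$ is the characteristic function of a box, and hence for every bounded Borel function $\zeta\ge0$ with compact support. So $I(\tau)$ can only decrease if we restrict its two terms to $\{(p,u)\in\cO'\}$ and $\{(p,u^\tau)\in\cO'\}$, where $\cO'\subset\cO$ is compact.

By (S1), over a neighbourhood of $\cO'$ and for small $\tau$, the superlevel sets of $u^\tau$ have endpoints $z_\pm-(1-e^{-\tau})m$. The corresponding quantities $P_\pm=(\alpha_\pm,\gamma_\pm)$ are
\[
P_\pm^\tau=P_\pm+\tfrac12(1-e^{-\tau})(P_\mp-P_\pm).
\]
Put $\mathcal E(\alpha,\gamma)=(1+|\gamma|^2)/\alpha$. Changing variable from $z$ to $l$, we obtain
\[
I(\tau)\ge\int_{\cO'}\psi^2\sum\big[\mathcal E(P_+)+\mathcal E(P_-)-\mathcal E(P_+^\tau)-\mathcal E(P_-^\tau)\big]\,dp\,dl .
\]
By \eqref{G}, the derivative of the bracket at $\tau=0$ is
\begin{align*}
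&\tfrac12\big(\na\mathcal E(P_+)-\na\mathcal E(P_-)\big)\cdot(P_+-P_-)\\
&\qquad=(G_+-G_-)\cdot(\alpha_+G_+-\alpha_-G_-)-\tfrac12\big(|G_+|^2-|G_-|^2\big)(\alpha_+-\alpha_-)\\
&\qquad=\tfrac12(\alpha_++\alpha_-)|G_+-G_-|^2 .
\end{align*}
Letting $\cO'$ exhaust $\cO$, we conclude that
\begin{equation}\label{lower}
\liminf_{\tau\to0^+}\frac{I(\tau)}\tau\ge\frac\cD2 .
\end{equation}

\medskip
\noindent{\bf Step 2 (Upper bound).}
Set $\delta=u^\tau-u$ and $\Om^\tau=\{u^\tau>0\}$. By \eqref{speed}, $\delta=O(\tau)$. By (S2), the set $\Om\triangle\Om^\tau$ lies within distance $\Lambda\tau$ of $\pa\Om$, so its part above the support of $\psi$ has measure $O(\tau)$. Integrating by parts in $\Om$ and using \eqref{serrin},
\begin{equation}\label{ibp}
\frac{I(\tau)}2=\int_\Om\delta\,\na u\cdot\na\psi^2-\int_\Om\psi^2f(u)\,\delta+\left[c\int_{\pa\Om}\psi^2u^\tau-\frac12\int_{\R^n}\psi^2|\na\delta|^2\right].
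\end{equation}
Let $F$ be the primitive of $f$ with $F(0)=0$. By (S2), $\int\psi^2(F(u^\tau)-F(u))=0$. Hence the second integral in \eqref{ibp} is $O(\tau^2)$.

To treat the bracket, extend $\nu$ to a $C^1$ vector field of length at most one. The divergence theorem outside $\Om$, where $\delta=u^\tau$, gives
\[
c\int_{\pa\Om}\psi^2u^\tau\le c\int_{\Om^\tau\setminus\Om}\psi^2|\na\delta|+O(\tau^2)\le\frac12\int_{\Om^\tau\setminus\Om}\psi^2\big(|\na\delta|^2+c^2\big)+O(\tau^2).
\]
Almost everywhere in $\Om\setminus\Om^\tau$ we have $|\na\delta|=|\na u|$, and $|\na u|=c+o(1)$ there by the Neumann condition. Therefore, by (S2),
\[
\int_{\Om^\tau\setminus\Om}\psi^2c^2=\int_{\Om\setminus\Om^\tau}\psi^2c^2=\int_{\Om\setminus\Om^\tau}\psi^2|\na\delta|^2+o(\tau).
\]
So the bracket in \eqref{ibp} is at most $o(\tau)$, and
\begin{equation}\label{upper}
\frac{I(\tau)}2\le\int_\Om\delta\,\na u\cdot\na\psi^2+o(\tau).
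\end{equation}

\medskip
\noindent{\bf Step 3 (Conclusion).}
At points where $(p,u)\in\cO$, we have $\delta/\tau\to m\,u_z$ by (S1). At almost every other point of $\Om$ we have $u_z=0$, by the area formula in one variable, and then $\delta/\tau\to0$ by \eqref{speed}. By dominated convergence and a change of variable,
\[
\frac1\tau\int_\Om\delta\,\na u\cdot\na\psi^2\ \longrightarrow\ \int_\cO\sum m\,\big(\na_pu(p,z_-)-\na_pu(p,z_+)\big)\cdot\na_p\psi^2\,dp\,dl .
\]
This limit is finite, so $\cD$ is finite by \eqref{lower} and \eqref{upper}. Since $|m|\le\Lambda$, the Cauchy--Schwarz inequality gives
\[
\frac\cD4\le2\Lambda\,\cD^{1/2}\left(\int_\cO|\na\psi|^2\sum\frac1{\alpha_++\alpha_-}\,dp\,dl\right)^{1/2}.
\]
By \eqref{G}, the last integral is at most $\int_\Om|\na\psi|^2u_z^2$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sym}}

Since $\na u$ is bounded and $|y|<\Lambda$ in $\Om$, Proposition \ref{prop:key} gives $\cD\le C\int_{\R^2}|\na\psi|^2$, with $C$ independent of $\psi$. In the plane there are cutoff functions that equal $1$ on any given disc and have arbitrarily small Dirichlet integral. Hence $G_+=G_-$ throughout $\cO$. By \eqref{G}, $\alpha_+=\alpha_-$ and $\gamma_+=\gamma_-$. This says that each midpoint $m$ is locally constant in $(p,l)$.

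Take any $(p,l)\in\cO$ and any one of the corresponding intervals, with midpoint $m$. Let $\tilde u$ and $\tilde\Om$ be the reflections of $u$ and $\Om$ in $\{z=m\}$. Then $u=\tilde u$ near $(p,z_+)$. The difference $u-\tilde u$ solves a linear equation with locally bounded potential in $\Om\cap\tilde\Om$. By unique continuation, it vanishes on a connected component $D$ of this set. At each point of $\pa D$ one of $u$ and $\tilde u$ vanishes, and hence both do. Since $\Om$ is connected, $D=\Om=\tilde\Om$. Thus $u$ is symmetric with respect to $\{z=m\}$.

As $\Om$ is bounded in the direction $z$, there is only one such hyperplane. So all the intervals have the same midpoint, and $u$ is nonincreasing in $|z-m|$.

The same argument applies to every direction of $\R^k$. Choose $x_0$ with $u(x_0,\cdot)\not\equiv0$, and let $y_0$ be the barycentre of this function. All the hyperplanes of symmetry just found contain $\R^2\times\{y_0\}$. The corresponding reflections generate the orthogonal group of $\R^k$ about $y_0$, and the theorem follows. \qed

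\appendix
\section{Appendix: two linear estimates}

We use the notation and the parity convention of Sections \ref{sec:cross} and \ref{sec:cat}.

\begin{lemma}\label{lem:v}
Let $\bg=(g,g_\pa)$ satisfy $\|\bg\|_2<\infty$. There is a unique function $v$ such that $\|v\|_{2,2}<\infty$, $v(s,\cdot)$ is orthogonal to $\varphi$ and $U_1$ in $L^2(B)$ for every $s$, and
\begin{equation}\label{lin}
\begin{cases}
v_{ss}-Lv=g-(\pi_0\bg)\varphi-(\pi_1\bg)U_1&\text{in }\R\times B,\\
\pa_\nu v-\beta v=g_\pa&\text{on }\R\times\pa B .
\end{cases}
\end{equation}
Moreover, $\|v\|_{2,2}\le C\|\bg\|_2$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the closed subspace of $H^1(\R\times B)$ defined by the parity and orthogonality conditions. By Lemma \ref{lem:spec} and the trace inequality, the form
\[
\mathcal B(v,\zeta)=\int_{\R\times B}\big(\na v\cdot\na\zeta-f'(U)v\zeta\big)-\beta\int_{\R\times\pa B}v\zeta
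\]
is coercive on $\mathcal H$.

Suppose first that $\bg$ has compact support, and let $\tilde g$ be the right-hand side of the first equation in \eqref{lin}. By the Lax--Milgram theorem there is $v\in\mathcal H$ with
\[
\mathcal B(v,\zeta)=-\int_{\R\times B}\tilde g\,\zeta+\int_{\R\times\pa B}g_\pa\,\zeta\qquad\text{for all }\zeta\in\mathcal H .
\]
Both sides vanish when $\zeta$ is a function of $s$ times $\varphi$ or $U_1$. So $v$ is a weak solution of \eqref{lin}.

Fix $\sigma\in\R$ and let $E(s)=e^{-\lambda|s-\sigma|}$, $\lambda>0$. Multiplication by $E$ preserves $\mathcal H$, and
\[
\mathcal B(Ev,Ev)=\mathcal B(v,E^2v)+\lambda^2\|Ev\|_{L^2}^2 .
\]
For a small fixed $\lambda$, coercivity gives
\begin{equation}\label{agmon}
\|Ev\|_{H^1}\le C\big(\|E\tilde g\|_{L^2}+\|Eg_\pa\|_{L^2}\big)\le C\rho(\sigma)^{-2}\|\bg\|_2 ,
\end{equation}
where we used $\rho(\sigma)\le(1+|s-\sigma|)\rho(s)$. Local regularity and the Schauder estimates for the Robin problem \cite{GT} now give $\|v\|_{2,2}\le C\|\bg\|_2$.

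General data are treated by cutting them off in $s$ and passing to the limit. Estimate \eqref{agmon} also applies to the difference of two solutions, and this gives uniqueness.
\end{proof}

\begin{lemma}\label{lem:J}
If $J\eta=g$ on $\R$ and $\eta(0)=\eta'(0)=0$, then $\|\eta\|_*\le C\ve^{-2}\|g\|_{0,5/2}$.
\end{lemma}

\begin{proof}
We may assume $\|g\|_{0,5/2}=1$. We consider $s\ge0$, the other half-line being symmetric. The equation reads
\begin{equation}\label{flux}
(\rho^2\eta')'=\rho^2g-6\ve^2\rho^{-4}\eta .
\end{equation}
We integrate twice and use $\int_\sigma^\infty\rho^{-2}\le C/(\ve\rho(\sigma))$ for $\sigma\ge0$. This gives
\[
|\eta(s)|\le\frac C\ve\int_0^s\rho^{-3/2}+C\ve\int_0^s\rho^{-5}|\eta| .
\]
By \eqref{weights} and Gronwall's inequality, $|\eta|\le C\ve^{-2}$. Then \eqref{flux} gives
\[
|\eta'|\le C\rho^{-2}\int_0^s\rho^{-1/2}\le C\ve^{-1}\rho^{-3/2}.
\]
Finally, $\eta''=g-2b\eta'-6\kappa^2\eta$. Together with \eqref{weights}, this yields first $|\eta''|\le C\rho^{-5/2}$ and then $\|\eta''\|_{0,5/2}\le C$.
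\end{proof}

\end{document}
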